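\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\casehead}[1]{\smallskip\noindent\textit{#1}\enspace}
\numberwithin{equation}{section}

\title{Semistability of normal bundles of general nonspecial curves\\
in every genus at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in characteristic zero, a general nonspecial curve of
genus $g\ge3$ and degree $d$ in $\PP^n$ has semistable normal bundle
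for all $n\ge3$ and $d\ge n+g$. There are no exceptions. Liu had
reduced this statement, in each genus, to a finite list of undecided
cases. With the known results in genus one and two, it follows that
exactly four nonspecial types of positive genus are unstable. The proof
degenerates the curve to a rational normal curve with secant lines and
varies the weight given to the lines in the degree of a subbundle. It
uses no computer calculation.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $C\subset\PP^n$, $n\ge3$, be a smooth nondegenerate curve of genus
$g$ and degree $d$ over an algebraically closed field of characteristic
zero. It is \emph{nonspecial} if $H^1(\OO_C(1))=0$. Such curves exist
when $d\ge n+g$, and they form an irreducible family. The normal bundle
$N_C$ is \emph{semistable} if no subbundle has a larger ratio of degree
to rank. We decide when the general member of the family has this
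property.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $g\ge3$, $n\ge3$ and $d\ge n+g$. The normal bundle of a general
nonspecial curve of genus $g$ and degree $d$ in $\PP^n$ is semistable.
\end{theorem}

Liu proved this for $d=n+g$ and $n\ge3g+1$, and for
$n\ge10g^2-10g+4+(5g-3)(d-n-g)$. Liu also showed that in genus $g$ it
would follow from a list of $(4g-3)(20g^2-26g+7)$ cases
\cite[Corollary 2.3, Theorems 9.3 and 10.1]{Liu}.
Theorem~\ref{thm:main} settles these lists in all genera. Adding the
results in genus one \cite[Theorem 3.1]{CS} and genus two
\cite[Theorem 5.1]{Liu} gives a complete classification.

\begin{corollary}
A general nonspecial curve of genus $g\ge1$ and degree $d$ in $\PP^n$,
$n\ge3$, has unstable normal bundle if and only if $g=2$ and
$(n,d)\in\{(3,5),(4,6),(5,7),(6,8)\}$.
\end{corollary}

For nonspecial curves of positive genus, this answers the semistability
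part of \cite[Problem 5.28]{Survey}. The bundle in
Theorem~\ref{thm:main} is stable if $\gcd(n-1,2d+2g-2)=1$, and
Proposition~\ref{prop:bands} gives further stable cases. It is not
always stable: for $(g,n,d)=(3,4,7)$ it is a sum of line bundles
\cite[Section 1.1]{CJL}. We do not determine all the strictly semistable
cases.

\subsection{Obstacles}

A twist of $N_C$ has rank $r=n-1$ and slope $\mu=(4g+2c)/r$, where
$c=d-n-g$. Interpolation gives semistability only when $\mu$ is an
integer. Liu's induction on $c$ needs the small values of $c$ as input,
in every rank, and its hyperelliptic starting point is unstable for
$r<3g$. Nodal degenerations do reach these ranks. However, a bundle of
nonintegral slope is never semistable on a rational component, so the
components cannot be treated one at a time.

\subsection{The main ideas}

\paragraph{Weighted degrees.}
We degenerate to a rational normal curve with $g$ secant lines, and
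count the contribution of the lines to the degree of a subbundle with a
weight $\omega$. Semistability is a convex condition on the weight. To
obtain it at $\omega=1$, it is therefore enough to prove it at one weight
on each side of $1$. We choose weights for which the weighted slope is
an integer.

\paragraph{Symmetric interpolation.}
At such a weight the question concerns curves on $\PP^1\times\PP^1$ with
simple and double points at $g$ pairs $(p,p')$, $(p',p)$. Cutting the
Newton rectangle along a diagonal separates the two members of each pair
and leaves two classical problems about plane curves. This handles
$r\le2g$.

\paragraph{Fractional slopes.}
For $r>2g$ an integral slope may be out of reach. We then project from
points of the curve, and adjust the weight until the quotient has the
same slope as the kernel. This handles every $\mu\ge4/3$.

\paragraph{Small slopes.}
For $\mu<4/3$ we prove bounds for complete embeddings that are stronger
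than stability. In rank greater than $4g$ they come from projecting from
the ramification divisor of a general pencil of degree $g+1$. These
bounds allow Liu's induction to run on the whole region $\mu<4/3$.

\subsection{Relation to earlier work}

The closest work is \cite{Liu}. Section~\ref{sec:small} uses its pointing
models and follows the induction of its Section~9, with sharper input.
Our projection from a ramification divisor is modeled on its projection
from Weierstrass points. Pencils of degree $g+1$ also occur in the study
of Gaussian maps in \cite{BEL}.

Stability is classified in $\PP^3$ by Coskun--Larson--Vogt \cite{CLV} and
in $\PP^4$ by Coskun--Jovinelly--Larson \cite{CJL}. The latter paper
controls a secant-line degeneration through several modifications of the
normal bundle at once, and our weights are a convex form of that idea.
Coskun--Smith \cite{CS} treat large degree or genus, and Ran \cite{Ran}
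treats large degree. Du--Sun \cite{DS} prove stability for all complete
embeddings with $g\ge2$ and $d-g-1\ge4g(4g+1)$. The cutting of Newton
polygons is the method of Dumnicki \cite{Dum} and Draisma \cite{Dra}. The
use of cyclic covers in Lemma~\ref{lem:kernel} is standard for bundles on
a nodal cubic \cite{BDG}.

\subsection{Organization}

Section~\ref{sec:conv} fixes notation. Section~\ref{sec:secant}
introduces weighted degrees, and Section~\ref{sec:interp} relates them to
interpolation. Sections~\ref{sec:integral} and~\ref{sec:fractional}
produce integral and fractional weighted slopes.
Section~\ref{sec:small} treats $\mu<4/3$ and finishes the proof.

\section{Conventions and first reductions}\label{sec:conv}

From now on $g\ge3$. Let $C$ be embedded by $V\subset H^0(L)$, let
$\Lambda$ be a line bundle of degree two, and put, as in \cite{Liu},
\[
 r=n-1,\quad c=d-n-g,\quad k=2g+c,\quad \mu=2k/r,\quad
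 F=N_C\otimes L^{-1}\otimes\Lambda^{-1}.
\]
Then $\rk F=r$ and $\deg F=2k$. We call the \emph{type} $(r,k)$
semistable if the general such $F$ is. Upper bounds for the degrees of
subsheaves pass from a special member of a family to the general member.

The bundle $N_C^*\otimes L\subset V\otimes\OO_C$ has fiber $V(-2x)$ at
$x$. Let $z\in C$, and let $v\in V^*$ lie off the tangent line at $z$.
The \emph{tail} $(z,v)$ is the modification whose dual consists of the
local sections $\Phi$ for which $\langle v,\Phi\rangle$ vanishes doubly
at $z$. It raises the degree by two. By \cite[Lemma 3.4]{CS}, the general
bundle of type $(r,k+h)$ specializes to that of type $(r,k)$ with $h$
general tails.

\begin{lemma}\label{lem:known}
The type $(r,k)$ is semistable if $\mu$ is an integer, if $r\le3$, or if
$c\ge r$ and $(r,k-r)$ is semistable.
\end{lemma}
\begin{proof}
The first case follows from interpolation \cite[Theorem 1.3]{ALY}; see
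\cite[Corollary 2.10]{CS}. It includes $r=2$. For $r=3$, the unstable
Brill--Noether curves of genus at least three have $(g,d)=(6,9)$ or
$(7,10)$ \cite[Theorem 1.1]{CJL}, and these are special. For the last
case, bring $r$ general tails to one point $z$, as in \cite{CS}. The
limit is $F(2z)$.
\end{proof}

Let $T(m,a)$ be the set of monomials $x^iy^j$ with $0\le i<m$ and
$0\le j<a+i$. It has $ma+\binom m2$ elements. After a monomial
substitution it spans the plane curves of degree $a+m-2$ with one
assigned point of multiplicity $\max(a-1,0)$.

\begin{lemma}[Ciliberto--Miranda]\label{lem:CM}
Let $m\ge2$. Then $u$ general points, of which $\delta$ are double and
the rest simple, impose conditions of maximal rank on $T(m,a)$, with the
following exception: $\delta=u$, $|T(m,a)|=3u$, and either $m=3$ with $a$
odd, or $(m,a)\in\{(4,0),(5,1),(6,0)\}$. In the exceptional case the
solution space has dimension one.
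\end{lemma}
\begin{proof}
By \cite[Lemma 7.1 and Section 8]{CM}, the special systems with one point
of arbitrary multiplicity and further general double points are
$\mathcal L_4(2^5)$, $\mathcal L_{2e}(2e-2,2^{2e})$ and certain
$\mathcal L_e(e,2^\delta)$. The first two consist of one curve, and the
last has $m=1$. A general simple point imposes a condition on any nonzero
system.
\end{proof}

\section{Secant degenerations and weighted degrees}\label{sec:secant}

Let $r\ge4$. Let $Y\subset\PP^n$ be the rational normal curve, with $V$
the polynomials of degree at most $n$ in $y$. Let $X$ be the union of $Y$
and $g$ general secant lines $\ell_a=\overline{p_ap_a'}$. Since
$H^1(\OO_X(1))=0$, the curve $X$ is a limit of nonspecial curves of
degree $n+g$ \cite{HH}. Take $\Lambda$ of degree two on $Y$ and zero on
the lines, and add $c$ general tails on $Y$. The resulting bundle $F_X$
is a specialization, in two steps, of the general bundle of type $(r,k)$.
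Put
\[
 G=G(r,k)=F_X|_Y,\qquad \deg G=2g+2c.
\]

We call $P_a=(p_a,p_a')$ and $P_a'=(p_a',p_a)$ the \emph{ends} of
$\ell_a$. They are points of $\PP^1\times\PP^1$, and they also label the
nodes $p_a$ and $p_a'$ of $X$. The bundle $N_X|_Y$ is the modification of
$N_Y$ at each node toward the line \cite{HH}. Write sections of its dual,
twisted by $L$, as $\Phi=(x-y)^2w(x,y)$. Then
\[
 H_s:=H^0(G^*(s-1))
\]
is the space of polynomials $w$ of bidegree at most $(s-1,r-1)$ which
vanish at the $2g$ ends and satisfy the $c$ tail conditions.

Let $Z_a\subset V^*$ be the four-dimensional span of the tangent lines at
$p_a$ and $p_a'$. On $\ell_a$ there is an exact sequence
\[
 0\longrightarrow\Pi_a\otimes\OO(1)\longrightarrow F_X|_{\ell_a}
 \longrightarrow(V^*/Z_a)\otimes\OO\longrightarrow0,\qquad\dim\Pi_a=2.
\]
So at either end $P$ of $\ell_a$, the fiber $G_P$ contains $\Pi_a$ with
quotient $V^*/Z_a$. One summand $\OO(1)$ points toward the tangent line
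at $p_a$. Near $p_a$ it is the normal bundle of $X$ in the cone over $Y$
with vertex $p_a'$ (compare \cite[Section 8]{ALY}). Its two fibers
therefore pair with $w$ as nonzero multiples of $w_x(P_a)$ and
$w_y(P_a')$. The other summand gives $w_y(P_a)$ and $w_x(P_a')$. Hence
the map $H_s\to\Pi_a^*$ at an end is the differential of $w$ at that end.
The two images of $w$ in $\Pi_a^*$ are linearly dependent exactly when
\[
 Q_a(w):=w_y(P_a)w_y(P_a')-\kappa\,w_x(P_a)w_x(P_a')=0 .
\]
The constant $\kappa\ne0$ does not depend on $(p_a,p_a')$, because the
construction is invariant under affine changes of coordinate on $Y$.

For a subbundle $S\subset G$ of rank $t$, let $\bar S_P$ be the image of
$S_P$ in $V^*/Z_a$, and define
\begin{gather*}
 \nu(S)=\sum_a\bigl(t-\dim(\bar S_{P_a}+\bar S_{P_a'})\bigr),\qquad
 \lambda(S)=\sum_a\dim\bigl((S_{P_a}\cap\Pi_a)\cap(S_{P_a'}\cap\Pi_a)\bigr),\\
 \pi(S)=\sum_a\bigl(\dim(S_{P_a}\cap\Pi_a)+\dim(S_{P_a'}\cap\Pi_a)\bigr).
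\end{gather*}
Then $2\nu\le\pi$ and $2\lambda\le\pi$. For $S=G$ we have
$2\nu=2\lambda=\pi=4g$.

A \emph{weight} is a triple $\mathbf w=(\alpha,\beta,\gamma)$ of
nonnegative numbers. Put
\[
 \deg_{\mathbf w}S=\deg S+\alpha\nu(S)+\beta\lambda(S)+\gamma\pi(S).
\]
The \emph{slope} of the weight is
\begin{equation}\label{eq:slope}
 \sigma=\frac{\deg_{\mathbf w}G}r=\mu+\frac{2g(\omega-1)}r,
 \qquad\omega=\alpha+\beta+2\gamma.
\end{equation}
We say that $G$ is \emph{$\mathbf w$-semistable} if
$\deg_{\mathbf w}S\le\sigma\rk S$ for all $S$. In that case $\sigma$ is an
\emph{admissible slope} for $(r,k)$. The weights for which $G$ is
semistable form a convex set.

\begin{proposition}\label{prop:criterion}
If the general $F$ has a subbundle of rank $t$ and degree $e$, then $G$
has a subbundle $S$ of rank $t$ with
\begin{equation}\label{eq:limit}
 e\le\deg S+\min\{\nu(S),\lambda(S)\}.
\end{equation}
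Consequently $(r,k)$ is semistable if it has admissible slopes
$\sigma_-\le\mu\le\sigma_+$.
\end{proposition}
\begin{proof}
Specialize the subbundle and saturate it on each component. This gives
subbundles $S\subset G$ and $S_a\subset F_X|_{\ell_a}$ of rank $t$ with
\[
 e\le\deg S+\sum_a(\deg S_a-\varepsilon_a).
\]
Here $\varepsilon_a$ is the sum, over the two ends $P$ of $\ell_a$, of
the codimension of $S_P\cap(S_a)_P$ in $S_P$ \cite[Section 2]{CLV}.

The bundle $S_a$ contains $\Pi'\otimes\OO(1)$ for some $\Pi'\subset\Pi_a$
with $\dim\Pi'\ge\deg S_a$. So the $a$th term of $\lambda(S)$ is at least
$\deg S_a-\varepsilon_a$. Next let $I$ be the image of $S_a$ in
$(V^*/Z_a)\otimes\OO$. The kernel of $S_a\to I$ has degree at most its
rank. Thus $I$ lies in a trivial subbundle of rank at most
$h^0(I^*)=\rk I-\deg I\le t-\deg S_a$. So the $a$th term of $\nu(S)$ is
also at least $\deg S_a-\varepsilon_a$. This proves \eqref{eq:limit}.

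Put $\theta=e-\deg S$. If $G$ is $\mathbf w$-semistable, then
$\deg S+\omega\theta\le\sigma t$. By \eqref{eq:slope} this reads
\[
 e-\mu t\le(\omega-1)(2gt/r-\theta).
\]
The right side is nonpositive for one of the two given slopes.
\end{proof}

\section{Interpolation at symmetric pairs of points}\label{sec:interp}

For an integer $s\ge1$ put
\[
 N=sr-2g-2c,\qquad\Delta=sr-2k=N-2g,\qquad\delta=\lfloor N/2\rfloor.
\]
For a subspace $A\subset H_s$, let $\rho_P(A)$ be the dimension of its
image in $\Pi_a^*$ at the end $P$. Let $\rho_a(A)$ be the dimension of
the sum of its images at the two ends of $\ell_a$. A subbundle
$S\subset G$ of rank $t$ gives the subspace
$A=A_s(S)=H^0((G/S)^*(s-1))$, and
\begin{equation}\label{eq:A}
 \dim A\ge\deg S-st+N,\qquad\sum_P\rho_P(A)\le4g-\pi(S),\qquad
 \sum_a\rho_a(A)\le2g-\lambda(S).
\end{equation}

\begin{lemma}\label{lem:test}
Let $0\le N\le4g$. In each of the following cases $s$ is admissible.
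\begin{enumerate}[(i)]
\item $N$ is even, and for some set $D$ of $\delta$ ends no nonzero member
of $H_s$ is singular along $D$. Then $G$ is $(0,0,N/4g)$-semistable.
\item $\dim H_s\le N$; no nonzero member is singular at all ends; and
$\dim A\le N/2$ whenever $\rho_a(A)\le1$ for all $a$. Then $G$ is
$(0,N/2g,0)$-semistable.
\item $N$ is odd, and for some set $D$ of $\delta$ ends no nonzero member
singular along $D$ satisfies $Q_g=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $\dim A\le\sum_{P\in D}\rho_P(A)$. The configuration is
general, so this remains true after permuting the lines or exchanging the
ends of a line. Averaging gives $\dim A\le(N/4g)\sum_P\rho_P(A)$. Now use
\eqref{eq:A}.

(ii) The function $\dim A-(N/2g)\sum_a\rho_a(A)$ is supermodular, so it
has a unique largest maximizer. The numbers $\rho_a$ of this maximizer
are constant on a dense open set of ordered configurations, and
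relabeling the lines permutes them. Hence they are all equal. According
as their value is $2$, $0$ or $1$, the three hypotheses show that the
maximum is zero. Use \eqref{eq:A} again.

(iii) A quadratic form has a nontrivial zero on any plane, so
$\dim H_s\le2\delta+1$. If $\rho_g(A)\le1$, then $Q_g$ vanishes on $A$,
and $\dim A\le\sum_{P\in D}\rho_P(A)$. Thus (ii) applies.
\end{proof}

The next lemma allows us to impose the tails last.

\begin{lemma}\label{lem:tail}
Consider the polynomials of bidegree at most $(s-1,r-1)$ which vanish at
all ends. Let $\mathcal Y$ be the cone in this space defined by
singularity at some ends, some equations $Q_a=0$, and some tails. A
further general tail cuts $\mathcal Y$ down to dimension at most
$\max(0,\dim\mathcal Y-2)$.
\end{lemma}
\begin{proof}
Put $e=\dim\PP\mathcal Y$. We count the triples $([w],z,v)$ in which
$w\in\mathcal Y$ satisfies the tail $(z,v)$, with $z$ different from the
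points already used. The number of conditions on $v$ is the rank of the
pair $\Phi(z),\Phi'(z)\in V$.

Pairs $([w],z)$ of rank two form a family of dimension at most $e+1$.
Since $\Phi(x)\in V(-x)$, the map $x\mapsto[\Phi(x)]$ is not constant. So
pairs of rank one have dimension at most $e$. In rank zero we have
$w=(x-z)^2w_0$, and then $f(x)w_0\in\mathcal Y$ for every quadratic $f$.
Such $[w_0]$ form a family of dimension at most $e-2$, so these pairs have
dimension at most $e-1$. The triples therefore have dimension at most
$e-1+\dim V$, while the tails have dimension $1+\dim V$.
\end{proof}

\subsection{The diagonal cut}

Let $m=\min(r,s)\ge2$, and choose $a_1,a_2\ge0$ with $a_1+a_2=|r-s|+1$.
Put $T_i=T(m,a_i)$, so that
\[
 |T_1|=sr/2-\tau,\qquad|T_2|=sr/2+\tau,\qquad\tau=m(a_2-a_1)/2.
\]
We omit the tails. The situation is then symmetric in $x$ and $y$, so we
may suppose $s\le r$. With $h=a_2-\frac12$, write
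$w=\sum c_{ij}\epsilon^{|j-i-h|}x^iy^j$. As $\epsilon\to0$,
\[
 \epsilon^{h}w(\epsilon x,y/\epsilon)\to w_1=\sum_{j-i>h}c_{ij}x^iy^j,
 \qquad
 \epsilon^{-h}w(x/\epsilon,\epsilon y)\to w_2=\sum_{j-i<h}c_{ij}x^iy^j.
\]
Here $w_2$ ranges over the span of $T_2$. After inverting both variables,
$w_1$ ranges over the span of $T_1$. Take $p_a=\xi_a/\epsilon$ and
$p_a'=\epsilon\xi_a'$. The conditions at $P_a$ become conditions on $w_2$
at the general point $(\xi_a,\xi_a')$, and those at $P_a'$ become
conditions on $w_1$ at $(\xi_a',\xi_a)$. The linear system thus
degenerates to the direct sum of two systems with general base points. We
call this the \emph{cut}.

\begin{lemma}\label{lem:cut}
Let $l\in\{0,2,3\}$. Put $u=g$ if $l=0$, and $u=g-1$ otherwise. Let
$0\le\delta_1,\delta_2\le u$ satisfy
\[
 u+2\delta_1\le|T_1|,\qquad u+2\delta_2+l\le|T_2|,\qquad l\le a_2.
\]
Suppose that $u$ general points, $\delta_i$ of them double, impose
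conditions of maximal rank on $T_i$. If $l>0$, suppose the same for
$\delta_2$ and $T(m-1,a_2+1)$. Then vanishing at all ends and singularity
along
$D=\{P_1',\dots,P'_{\delta_1},P_1,\dots,P_{\delta_2}\}$
are independent conditions in bidegree $(s-1,r-1)$. If $l=3$, then $Q_g$
is not identically zero on the solution space.
\end{lemma}
\begin{proof}
For $l=0$ this is immediate from the cut. For $l>0$, place the first
$g-1$ pairs as above, and take $p_g=\epsilon\xi$, $p_g'=\epsilon\xi'$. The
last two ends then impose $w_2(0,\xi')=w_2(0,\xi)=0$, and $Q_g$ tends,
after rescaling, to $(w_2)_y(0,\xi')\,(w_2)_y(0,\xi)$.

The polynomials $w_2$ satisfying the other conditions form a space of
dimension $e\ge l$. Those divisible by $x$ form the corresponding system
on $T(m-1,a_2+1)$, of dimension $\max(0,e-a_2)$. So restriction to $x=0$
has rank $\min(e,a_2)\ge l$. For general $\xi,\xi'$ the two values are
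therefore independent. When $l=3$, they remain so together with either
one of the two derivatives.
\end{proof}

If $\delta_1+\delta_2=\delta$, with $l=3$ exactly when $N$ is odd, then
the cone obtained in Lemma~\ref{lem:cut} (including $Q_g=0$ when $l=3$)
has dimension $2c$. By Lemmas~\ref{lem:tail} and~\ref{lem:test}, the slope
$s$ is then admissible.

\begin{lemma}\label{lem:low}
\begin{enumerate}[(a)]
\item Let $D$ be any set of ends, and let $r\ge g+|D|$. Vanishing at all
ends and singularity along $D$ are independent conditions in bidegree
$(1,r-1)$.
\item Double points at all $2g$ ends impose independent conditions in
bidegree $(2,2g-1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) No curve of bidegree $(1,g-1)$ contains all ends. This is
Lemma~\ref{lem:cut} with $l=0$ and $a_1=a_2$ if $g$ is odd, and with $l=2$
and $a_2=g/2$ if $g$ is even. The solutions in (a) are the products of
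the horizontal lines through $D$ with curves of bidegree $(1,r-1-|D|)$
through all ends. They form a space of dimension $2(r-|D|-g)$, as
required.

(b) There are $6g$ conditions on $6g$ coefficients. Suppose $w\ne0$ is a
solution. Its discriminant in $x$ has degree at most $4g-2$ and has $2g$
double roots, so it vanishes. Thus $w=f(y)w_0^2$, where $w_0$ defines a
smooth curve of bidegree $(1,j)$. If $w_0$ misses $i$ ends, then $f$ has
$i$ double roots, so $i+j\le g-1$. The union of $w_0$ with $i$ horizontal
lines contradicts (a).
\end{proof}

\section{Integral admissible slopes}\label{sec:integral}

\begin{proposition}\label{prop:easy}
Let $r\ge4$ and $|\Delta|\le2g$.
\begin{enumerate}[(a)]
\item If $s=1$ and $\Delta\le0$, then $G$ is $(0,N/2g,0)$-semistable.
\item If $s=2$, then $G$ is $(0,0,N/4g)$-semistable.
\item If $s\ge3$, $r\ge2g$ and $\Delta\ne2g-1$, then $s$ is admissible.
For even $N$, the bundle $G$ is $(0,0,N/4g)$-semistable.
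\end{enumerate}
\end{proposition}
\begin{proof}
In (a) we have $N\le2g$ and $Q_a=w_y(P_a)w_y(P_a')$. A subspace with all
$\rho_a\le1$ has a common double root at one end of each line. Applying
Lemma~\ref{lem:tail} to the $2^g$ choices, we find that its dimension is
at most $\max(0,N-g)\le N/2$. The other hypotheses of
Lemma~\ref{lem:test}(ii) follow in the same way. Parts (b) and (c) follow
from Lemmas~\ref{lem:low}, \ref{lem:tail} and~\ref{lem:test}. For odd $N$
we have $\delta\le2g-2$, so $D$ can be chosen to avoid the ends of
$\ell_g$, and then $Q_g$ is not identically zero.
\end{proof}

\begin{proposition}\label{prop:smallrank}
Let $4\le r<2g$ and $c<r$, and suppose that $\mu$ is not an integer. If
$(g,r,c)\ne(5,5,1),(5,6,0)$, there is an admissible integer on each side
of $\mu$.
\end{proposition}
\begin{proof}
If $r\le g$, let $s$ be the nearest integer on the given side with $r+s$
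odd. Then $\mu>4$ and $|\Delta|\le2r-2$. If $r>g$, let $s$ be
$\lfloor\mu\rfloor$ or $\lceil\mu\rceil$. Then $2<\mu<6$ and $|\Delta|<r$,
and $\mu<4$ if $c=0$. By Proposition~\ref{prop:easy}(b) we may assume
$s\ge3$. Note that $c=0$ forces $r\ge5$.

\casehead{Step 1: $c=0$, $r>g$ and $s=3$.}
We check Lemma~\ref{lem:test}(ii). Its first two hypotheses follow from
Lemma~\ref{lem:low}. For the third, fix any tangent direction at each
end. Let $W_j$ be the space of polynomials of bidegree at most $(2,j-1)$
through the ends with these tangents. By Lemma~\ref{lem:low}(b),
$\dim W_{2g}=2g$.

If $W_r$ has rank at least two over the rational functions in $y$, then
$\dim W_{j+1}\ge\dim W_j+2$ for $j\ge r$. Hence
$\dim W_r\le2r-2g\le N/2$.

If the rank is one, $W_r$ consists of the multiples of one polynomial of
$y$-degree $e$, and has dimension $r-e$. No curve of bidegree
$(2,\lfloor g/2\rfloor-1)$ contains all ends. This is clear for $g=3$, and
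for $g\ge4$ the most even cut has both pieces of size at most $g$. So
$e\ge(g-1)/2\ge g-r/2$, and again $\dim W_r\le N/2$.

In all remaining cases with $c=0$ we have
\begin{equation}\label{eq:delta}
 2\le\delta\le2g-2.
\end{equation}
Indeed, either $r<g$ and $|\Delta|\le2g-4$, or $s=4$, $g<r<4g/3$ and
$\delta=2r-g$.

\casehead{Step 2: $r+s$ odd, with $c\ge1$ or $\delta$ even.}
Take $a_1=a_2$, so that $|T_i|=g+c+\delta$. Apply Lemma~\ref{lem:cut} with
$l=0$ and $(\delta_1,\delta_2)=(\lfloor\delta/2\rfloor,\lceil\delta/2\rceil)$.
An exception in Lemma~\ref{lem:CM} requires $c\le1$ and $\Delta\ge2g-2$,
together with either $s=3$, or $g=5$ and $\{r,s\}=\{5,6\}$. If $s=3$ and
$\Delta>0$, then $r>g$ and $\Delta\le r-2<2g-2$. For our choice of $s$,
the second possibility occurs only at $(5,5,1)$.

\casehead{Step 3: $r+s$ odd, $c=0$ and $\delta$ odd.}
Again take $a_1=a_2$. Suppose first that $|r-s|\ge3$. Use $l=2$ and
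$(\delta_1,\delta_2)=(\frac{\delta+1}2,\frac{\delta-1}2)$. By
\eqref{eq:delta}, $\delta_2<\delta_1\le g-1$. An exception would require
$s=3$ and $\delta=2g-3$. Outside Step~1, however, $s=3$ implies $\Delta<0$
and $\delta<g$.

Now let $|r-s|=1$. Both pieces are systems of plane curves of degree
$m-1\ge3$, of size $g+\delta<3g$. The cut gives the first two hypotheses
of Lemma~\ref{lem:test}(ii). Tangent directions have limits under the
cut. So for the third hypothesis it suffices to show that the plane curves
of degree $m-1$ through $g$ general points, with arbitrary assigned
tangents, form a space of dimension at most $(\delta-1)/2$.

Set three points aside, and require singularity at $(\delta-3)/2\le g-3$
of the others. This costs at most $(\delta-3)/2$ dimensions. The curves
through these $g-3$ simple and double points form a six-dimensional space,
which maps isomorphically to the $2$-jets at a general point. This is
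Lemma~\ref{lem:CM} for $T(m-3,4)$; if $m=4$, then $(g,r,\delta)=(7,5,3)$
and there are no double points. Contract the three remaining points to
that general point by a homothety. The limit is the system of conics
through three noncollinear points with assigned tangents. Such a conic has
three coefficients, and the tangents impose a nontrivial relation on each
pair of them. So this system has dimension at most one, which proves the
bound.

\casehead{Step 4: $r$ and $s$ even.}
Here $r>g$, $s\in\{4,6\}$ and $2\le\delta\le2g-2$. Take $a_2=a_1+1$, so
that $\tau=m/2\le3$.

If $c\ge1$, use $l=0$ with
$\delta_2=\min\{g,\delta,\lfloor(\delta+c+\tau)/2\rfloor\}$ and
$\delta_1=\delta-\delta_2$. For each of the three values of the minimum we
have $2\delta_1\le\delta+c-\tau$, as required. An exception would need
$r=s=6$ and $g=5$, which forces $c\ge r$.

If $c=0$, then $s=4$, $r\ge6$ and $\tau=2$. For even $\delta$, use $l=0$
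and $(\delta_1,\delta_2)=(\frac\delta2-1,\frac\delta2+1)$. For odd
$\delta$, use $l=2$ and $(\frac{\delta-1}2,\frac{\delta+1}2)$. Only
$T(3,a_2+1)$ can be exceptional. That requires $4a_2+6=3g-1$ and
$3a_2+6=3g-3$, which is the case $(5,6,0)$.

\casehead{Step 5: $r$ and $s$ odd, $c\ge1$.}
Here $r>g$, $s\in\{3,5\}$ and $\delta\le2g-2$. With $l=3$, the
inequalities of Lemma~\ref{lem:cut} are
\[
 2\delta_1\le\delta+c+\tfrac32-\tau,\qquad
 2\delta_2\le\delta+c-\tfrac32+\tau,\qquad a_2\ge3.
\]
If $r\ge s+4$, they hold for $a_2=a_1+1$ and
$(\delta_1,\delta_2)=(\lfloor\delta/2\rfloor,\lceil\delta/2\rceil)$. No
exception occurs: for $s=3$ we have $u+2\delta_i<|T_i|$, and for $s=5$ we
have $a_i\ge2$.

There remain $(s,r)=(3,5),(5,5),(5,7)$. If $|\Delta|+r\le2g$, move $s$ one
unit away from $\mu$, and use Proposition~\ref{prop:easy}(b) or the
argument of Step~2. Otherwise $1\le c<r$ leaves only
$(g,r,c,s)=(3,5,3,3)$ and $(5,7,5,5)$. For these take $(a_1,a_2)=(0,3)$,
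with $(\delta_1,\delta_2)=(0,1)$ and $(3,4)$ respectively.
\end{proof}

Two types and one family need separate arguments.

\begin{proposition}\label{prop:special}
The types with $(g,r,c)=(5,6,0)$, $(5,5,1)$ and $(g,2g+1,2)$ are
semistable.
\end{proposition}
\begin{proof}
Suppose not. Let the maximal destabilizing subbundle of the general $F$
have rank $t$ and degree $e$, and take $S$ as in \eqref{eq:limit}.

\casehead{The two types of genus five.}
Both have $d=12$. The determinant of the maximal destabilizing subbundle
of $N_C$ is a rational function of $(C,L,V)$. It does not depend on $V$,
which varies in a Grassmannian. The generic Jacobian has endomorphism ring
$\mathbb Z$, so the determinant is a power of $L$ times a line bundle
depending only on $C$. The latter is a power of $K_C$, by the strong
Franchetta theorem \cite{Mes}. Its degree $e+14t$ is therefore divisible
by $\gcd(12,8)=4$.

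Put $s=3$ if $r=6$, and $s=4$ if $r=5$, so that $2k=sr+2$. Steps~1 and~2
above give $\deg S+\frac45\lambda(S)\le st$. Hence
$e\le st+\lambda(S)/5\le st+2$. If $e=st+1$, then $t\le2$, and $4$ does not
divide $e+14t$. If $e=st+2$, then $\lambda(S)=10$ and $\deg S=st-8$. By
\eqref{eq:A}, the space $A_{s+1}(S)$ has dimension at least $r-t$ and is
singular at all ends. For $r=6$, the cut with $(a_1,a_2)=(1,2)$ shows that
it is zero. For $r=5$, the cut $(0,1)$ bounds its dimension by one. Then
$t=4$ and $e+14t=74$, which is not divisible by $4$.

\casehead{The family $(g,2g+1,2)$.}
Here $\mu=2+2/r$. By Lemmas~\ref{lem:low}(b) and~\ref{lem:tail}, no
nonzero member of $H_3$ is singular at all ends. Together with
\eqref{eq:A} and Proposition~\ref{prop:easy}(b), this gives
\[
 \deg S+\pi\le3t+1,\qquad\deg S+\tfrac{g-1}{2g}\pi\le2t.
\]
Since $e\le\deg S+\lambda\le\deg S+\pi/2$, we obtain $e\le3t+1-\pi/2$ and
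$e\le2t+\pi/2g$. If $e\ge2t+2$, then $\pi=4g$ and $t\ge r$, which is
absurd. So $e=2t+1$ and $t\le g$. It follows that $t=\lambda=g$, $\pi=2g$
and $\deg S=g+1$.

Thus $A=A_2(S)$ has dimension at least $g-1$. By Lemmas~\ref{lem:low}(a)
and~\ref{lem:tail}, $\sum_{P\in D}\rho_P(A)\ge g-1$ for every set $D$ of
$g-1$ ends. As $\sum_P\rho_P\le2g$ and $\sum_a\rho_a\le g$, all $\rho_P$
and all $\rho_a$ equal one. So $A$ has a nonzero member which is singular
at $P_3,\dots,P_g$ and satisfies $Q_1=Q_2=0$.

Before the tails are imposed, the polynomials through the ends which are
singular at $P_3,\dots,P_g$ form a six-dimensional space. By
Lemma~\ref{lem:low}(a), the forms $Q_1$ and $Q_2$ have rank four on it and
have different kernels. Their common zero locus has dimension four, and
two general tails cut it to zero. This is a contradiction.
\end{proof}

\section{Pointing kernels and fractional slopes}\label{sec:fractional}

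If $\alpha+\beta+\gamma\le1$, then $\mathbf w$-semistability is open when
the tails vary. Indeed, suppose that saturating the flat limit of a family
of subbundles adds length $j_P$ at a node $P$. The limit of the fibers at
$P$ meets the saturated fiber in codimension at most $j_P$. Each of
$\nu,\lambda,\pi$ is upper semicontinuous in the fibers, and so drops by at
most $\sum j_P$ in the limit. The degree rises by at least $\sum j_P$.

\begin{lemma}\label{lem:kernel}
Let $b,h\ge1$. Let $K$ be the bundle on $\PP^1$ whose dual is the subsheaf
of $\OO^b$ on which $b+h$ general linear forms vanish doubly, each at its
own general point. Let $p,p'$ be general, and identify $K_p$ with $K_{p'}$
through $\OO^b$. Every subbundle $U\subset K$ of rank $u$ satisfies
\[
 \deg U+u-\dim(U_p+U_{p'})\le2(b+h)u/b.
\]
\end{lemma}
\begin{proof}
The assertion is open, by the argument just given, so one example
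suffices. Put $M=b+h$ and $j_i=\lfloor iM/b\rfloor$ for $i\in\mathbb Z$.
Index a basis $e_i$ of $\OO^b$ by $\mathbb Z/b$. At each $M$th root of
unity $z$ use the form $e_i\mapsto z^{-j_i}$, and take $p=0$, $p'=\infty$.
Put
\[
 \varphi_i=e_i+c_ix^{j_{i+1}-j_i}e_{i+1}+c_i'x^{d_i}e_{i+2},
 \qquad d_i=j_{i+2}-j_i,
\]
where $1+c_ix^{j_{i+1}-j_i}+c_i'x^{d_i}$ has a double root at $1$. Then
$c_i'\ne0$, and $\varphi_i$ satisfies all the conditions. The $\varphi_i$
for $i\in\mathbb Z/b$ are independent at $0$, and $\sum d_i=2M=\deg K$.
Hence $K=\bigoplus\OO(d_i)$, and the fiber of the $i$th summand at $\infty$
is identified with that of the $(i+2)$nd at $0$.

Regard $K$ as a bundle on the nodal curve obtained by gluing $0$ to
$\infty$. Pull it back to the \'etale cover which is a cycle of $b$ lines.
It splits there into line bundles of multidegree
$(d_i,d_{i+2},\dots,d_{i+2b-2})$. On $l$ consecutive components such a line
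bundle has degree less than $2lM/b+1$, and its total degree is $2M$. A
subsheaf supported on a proper arc has Euler characteristic at most the
degree on that arc minus one. So every subsheaf of the line bundle has
$\chi$ at most $2M/b$ times the sum of its ranks on the components. By
additivity the same holds for subsheaves of the direct sum.

The sections of $U$ that agree at $0$ and $\infty$ form a sheaf on the nodal
curve with $\chi=\deg U+u-\dim(U_0+U_\infty)$. Apply the bound to its
pullback.
\end{proof}

\begin{proposition}\label{prop:cone}
Let $R\ge4$, $k'\ge2g$ and $b,h\ge1$. Suppose that $G'=G(R,k')$ is
$(0,\beta,\gamma)$-semistable of slope $\sigma=2h/b$, with
\begin{equation}\label{eq:room}
 \gamma\ge\frac1{2g},\qquad\beta+\gamma\le1-\frac1{2g}.
\end{equation}
Then $\sigma$ is admissible for $(R+b,k'+h)$.
\end{proposition}
\begin{proof}
Put $\mathbf w=(1/g,\beta,\gamma-1/2g)$. Its entries have sum at most one.
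Since $2\nu\le\pi$, the bundle $G'$ is $\mathbf w$-semistable of slope
$\sigma$.

In $G(R+b,k'+h)$, specialize the vectors of $h$ tails to general vectors in
the span of $b$ general points $q_j\in Y$. Projection from this span gives,
for the special bundle $M$, an exact sequence
\[
 0\longrightarrow K(-2)\longrightarrow M\longrightarrow G'\longrightarrow0,
\]
with $K$ as in Lemma~\ref{lem:kernel}. In detail, $G'^*$ consists of the
$w$ divisible by $\prod(y-q_j)$. The vector
$\bigl((x-q_j)^2w(x,q_j)\bigr)_j$ satisfies one double vanishing condition
at each $q_j$ and at each of the $h$ tails. Comparing degrees shows that it
maps $M^*$ onto $K^*(2)$. The projection is an isomorphism on each
$\Pi_a$, and its kernel on $V^*/Z_a$ is the span of the $q_j$.

Let $S\subset M$ be a subbundle. Put $U=S\cap K(-2)$, of rank $u$, and let
$I\subset G'$ be the saturated image. Then $\deg S=\deg U+\deg I-j$, where
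$j$ is at least the sum over the nodes of the codimension of the image of
$S_P$ in $I_P$. We have $\lambda(S)\le\lambda(I)$, $\pi(S)\le\pi(I)$ and
\[
 \nu(S)\le\nu(I)+j+\sum_a\bigl(u-\dim(U_{p_a}+U_{p_a'})\bigr).
\]
Averaging Lemma~\ref{lem:kernel} over the $g$ lines now gives
$\deg_{\mathbf w}S\le\sigma u+\deg_{\mathbf w}I\le\sigma\rk S$, with equality
for $S=M$. So $M$ is $\mathbf w$-semistable of slope $\sigma$, and openness
finishes the proof.
\end{proof}

The slope $\mu$ of $(R+b,k'+h)$ is a weighted mean of $\sigma$ and
$2k'/R$. So $\sigma-\mu$ has the sign of $\sigma-2k'/R$.

\begin{proposition}\label{prop:large}
Every type with $c<r$ and $\mu\ge4/3$ is semistable.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:known} and Propositions~\ref{prop:criterion},
\ref{prop:smallrank} and~\ref{prop:special}, we may assume that $r\ge2g$,
that $(r,c)\ne(2g+1,2)$, and that $\mu$ is not an integer. Then $\mu<4$. We
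find an admissible slope on each side of $\mu$.

\casehead{Step 1: $j<\mu<j+1$ with $j\in\{2,3\}$.}
Let $jg\le k'\le(j+1)g$ and $\sigma\in[j,j+1]$. By
Proposition~\ref{prop:easy} and convexity, $G(2g,k')$ is
$(0,0,\gamma)$-semistable of slope $\sigma$, where
$\gamma=\frac12+(g\sigma-k')/2g$. Condition \eqref{eq:room} becomes
$|g\sigma-k'|\le g-1$.

Put $b=r-2g$ and $e=2k-jr>0$. By Proposition~\ref{prop:easy}, $j+1$ is
admissible unless $e<b$ or $e=b+1$. In the latter case $b$ is odd, and
$b\ge3$ because $(r,c)\ne(2g+1,2)$.

If $ge\le(g-1)b$, apply Proposition~\ref{prop:cone} with $k'=jg$ and
$\sigma=j+e/b$. Otherwise use $k'=jg+1$ and $\sigma=j+(e-2)/b$. This gives
an admissible $\sigma\ge\mu$ provided that $g(e-2)\ge b$. The inequality is
clear if $e=b+1$. If $i=b-e\ge1$, we know that $e\ge(g-1)i+1$, and we need
$(g-1)e\ge2g+i$. This fails only for $(g,i,e)=(3,1,3)$. But then $b=4$, so
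$r$ and $e$ are even, a contradiction.

For the lower side put $e=(j+1)r-2k$. If $e\ge b$, then $j$ is admissible.
If $e<b$, the same calculation applies to $k'=(j+1)g$ with
$\sigma=j+1-e/b$, or to $k'=(j+1)g-1$ with $\sigma=j+1-(e-2)/b$.

\casehead{Step 2: $4/3\le\mu<2$.}
Let $2g\le R\le3g$ and $\sigma\in[1,2]$. By Proposition~\ref{prop:easy} and
convexity, $G(R,2g)$ is $(0,\beta,\gamma)$-semistable of slope $\sigma$,
where
\[
 \beta=(2-\sigma)(R-2g)/2g,\qquad\gamma=(\sigma-1)(R-g)/2g.
\]
We use this with $\sigma=2c/(r-R)$. Condition \eqref{eq:room} becomes
\begin{equation}\label{eq:room2}
 (\sigma-1)(R-g)\ge1,\qquad R+g\sigma\le5g-1.
\end{equation}

The slope $2$ is admissible unless $i=r-3g-c\ge1$. In that case, if
$c\le(2g-1)i$, take $R=3g$. Then $\mu\le\sigma\le2-1/g$. If $c>(2g-1)i$,
take $R=3g-1$. Then $c\ge g(i+1)$, so
\[
 2>\sigma=\frac{2c}{c+i+1}\ge\frac{2g}{g+1}\ge\frac{4g}{3g-1}.
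\]
In both cases $\sigma\ge\mu$ and \eqref{eq:room2} holds.

The slope $1$ is admissible unless $r<2g+2c$. In that case $c\ge2$, since
$r>2g+c$. Take $b=\lceil2c/\mu\rceil$, so that
$R=r-b=\lfloor4g/\mu\rfloor$ and $1<\sigma\le\mu$. The second inequality of
\eqref{eq:room2} holds, because $R=3g$ only if $\mu=4/3$. The first reads
$(2c-b)(R-g)\ge b$, and it is clear if $b\le3c/2$. Otherwise $c\ge3$ is odd
and $b=(3c+1)/2$. Then $\mu<4c/(3c-1)\le3/2$, so
$R-g\ge\lfloor5g/3\rfloor\ge5$, and $5(c-1)\ge3c+1$ gives the inequality.
\end{proof}

\section{Slopes below \texorpdfstring{$4/3$}{4/3}}\label{sec:small}

\subsection{Complete embeddings}

In this subsection $c=0$, so $F$ has degree $4g$. We write $R$ for its
rank. For a saturated subsheaf $S$ of rank $0<t<R$ and degree $f$, put
$q=R-t$ and $e=4g-f$.

\begin{lemma}\label{lem:hyp}
Let $C$ be hyperelliptic, $R\ge3g$ and $f>0$. Then one of the following
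holds:
\[
 e\ge\min(2q,q+g);\qquad f\le t-1;\qquad
 e\ge\max(q+g-1,\,2q+3g-1-R).
\]
\end{lemma}
\begin{proof}
Let $\Lambda$ be the hyperelliptic pencil and $\iota$ its involution. We
use the following facts from \cite[Lemmas 4.1 and 4.3--4.5]{Liu}. There are
subbundles $\mathcal B\subset\mathcal R\subset F$ of ranks one and two. The
annihilator $\mathcal R^\perp\simeq(\Lambda^{-1})^{R-2}$ has general fiber
$V(-2x-2\iota x)$. If $\mathcal B\subset S$, then $e\ge\min(2q,q+g)$. If
$S\cap\mathcal R=0$, then $f\le h^0(S)\le t-1$. In the remaining case
$\rk(S\cap\mathcal R)=1$ and $f\le2t+g+1-R$. It is left to prove that
$e\ge q+g-1$ in this last case.

Put $W=(F/S)^*$. Then $W_0=W\cap\mathcal R^\perp$ has rank $q-1$. We have
$H^0(\Lambda^{g+1})=\operatorname{Sym}^{g+1}H^0(\Lambda)\oplus\langle\zeta\rangle$,
with $\zeta$ anti-invariant. So a section of $W\otimes\Lambda^g$ has the
form $\Phi(x)=\Phi_0(x)+\zeta(x)v$, with $\Phi_0$ invariant and $v\in V$.

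The section $\Phi(\iota x)=\Phi_0(x)-\zeta(x)v$ of $L$ vanishes on
$2\iota x$. Hence $\Phi(x)$ and $2\zeta(x)v$ have the same first jet at
$\iota x$. For general $x$ the first jets of $W_x$ at $\iota x$ span a
line. Any two of the vectors $v$ that occur therefore have zero Wronskian,
and are proportional. The sections with $v=0$ lie in
$W_0\otimes\Lambda^g\subset K_C^{R-2}$, which has at most $g(q-1)$
independent sections. Riemann--Roch gives $q(g+1)-e\le g(q-1)+1$.
\end{proof}

\begin{proposition}\label{prop:gap}
Let $F$ be general and complete, of rank $R\ge3g$. Every subsheaf of rank
$0<t<R$ and degree $f$ satisfies:
\begin{enumerate}[(i)]
\item $f\le4gt/(R+1)$, provided that $t\le R-2$ or $R\ge4g$;
\item $f\le4g(t-1)/(R-1)$, provided that $3g<R\le4g$, or that $R>4g$ and
$t\ge4$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that the subsheaf $S$ is saturated and that $f>0$.

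\casehead{Step 1: $R\le4g$.}
It suffices to treat a hyperelliptic curve. Put $j=4g-R\in[0,g]$. The two
claims read
\[
 e\ge q+1+\frac{(q+1)(j-1)}{R+1},\qquad e\ge q+\frac{q(j+1)}{R-1}.
\]
They follow from $e\ge q+\max(j,1)$ and from $e\ge q+j+1$ respectively.
Under the stated hypotheses they also follow from $e\ge2q$. This settles
the first two cases of Lemma~\ref{lem:hyp}, since $f\le t-1$ means
$e\ge q+j+1$.

It also settles the third case, except for $j=g$ in (i) and $j=g-1$ in
(ii). For $j=g$, use $e\ge2q-1$ when $q\ge4$, and $e\ge q+g-1$ when
$q\le3$. For $j=g-1$ we need $e\ge4q/3$. Use $e\ge2q-2$ when $q\ge3$, and
$e\ge q+g-1$ when $q\le2$.

\casehead{Step 2: a ramification divisor.}
Let $R=4g+R'$ with $R'\ge1$. The direction toward a point $p\in C$ defines
a line subbundle $T_p=\OO_C(2p)\Lambda^{-1}$ of $F$. Any infinite set of
these generates $F$ generically, so only finitely many lie in $S$.

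Choose a general $B\in\Pic^{g+1}(C)$. It is a pencil whose ramification
divisor $Z=p_1+\dots+p_{4g}$ is reduced, and no $T_{p_i}$ lies in $S$. The
bundle $L(-Z)=LK_C^{-1}B^{-2}$ is general. Projection from $Z$ gives
\[
 0\longrightarrow\bigoplus_iT_{p_i}\longrightarrow F
 \longrightarrow F'\longrightarrow0,
\]
where $F'$ is general and complete of rank $R'$. If $R'=1$, it is a line
bundle, coming from an immersion in $\PP^2$. It is semistable by
Proposition~\ref{prop:large} if $2\le R'\le3g$, and by
\cite[Corollary 2.3]{Liu} if $R'\ge3g$.

Put $\eta=K_CB^{-1}\Lambda$, of degree $g-1$. Then
$h^0(T_p\eta)=h^1(T_p\eta)=h^0(B(-2p))$. This is zero for $p\notin Z$, so
$H^1(F\eta)=0$ and $h^0(F\eta)=4g$. Each $T_{p_i}\eta$ has a section
$\theta_i$, and these sections form a basis of $H^0(F\eta)$.

No two of them have a common zero $x$. Otherwise
$K_CB^{-1}\sim x+D-2p_i\sim x+D'-2p_j$ with $D,D'$ effective. Since
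$K_CB^{-1}$ is not effective, $D+2p_j$ and $D'+2p_i$ are distinct divisors
of one line bundle $M$ of degree $g$, and $K_CB^{-1}=M(x-2p_i-2p_j)$. If
$h^0(M)=2$, then $M$ depends on $g-2$ parameters and determines $p_i,p_j$
up to finitely many choices. If $h^0(M)\ge3$, then $M$ depends on at most
$g-6$ parameters. In neither case can $B$ be general.

\casehead{Step 3: the bounds for $R>4g$.}
Let $U=S\cap\bigoplus T_{p_i}$ have rank $u$, and let the image
$I\subset F'$ have rank $i=t-u$. Then $u\ge h^0(S\eta)\ge f$ and
$\deg U\le0$. Hence $f\le\deg I\le4gi/R'\le4g$.

If $u>f$, then $t\ge f+1+fR'/4g=1+fR/4g$, which gives both claims.

Suppose $u=f$. A nonzero section of $S\eta$ involves at least two of the
$\theta_i$, so it vanishes nowhere. Hence $U\simeq(\eta^{-1})^f$, so
$\deg I=gf$ and $i\ge fR'/4$. This gives (i). If $i\ge2$, then
$i-1\ge i/g\ge fR'/4g$, which gives (ii). If $i=1$ and $t\ge4$, then
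$f\ge3$, so $R'=1$, and (ii) is an equality.
\end{proof}

\subsection{Incomplete embeddings}

We use three results of \cite{Liu}.
\begin{enumerate}[(L1)]
\item (Theorems 6.1 and 7.1.) For $0\le h\le c$ and $1\le b\le r-2$, the
general $F$ specializes to an extension $0\to P\to M\to F'\to0$, which we
call the \emph{model} $(h,b)$. Here $F'$ is general of type $(r-b,k-h)$,
and $P$ is semistable of rank $b$ and degree $2h$. Subsheaves of $P$ of
rank $u$ have degree at most an explicit integer $\Phi_{h,b}(u)$.
\item (Lemma 7.2.) Suppose that such a model has
$hr-kb=\varepsilon=\pm1$ and semistable $F'$, and that the general $F$ is
unstable. Then $r$ and $b$ are odd. The maximal destabilizing subbundle has
rank $t=(r+\varepsilon b)/2$ and degree $k+\varepsilon h$, and $F'$ has a
subsheaf of rank $(r-b)/2$ and degree $k-h$.
\item (Lemma 5.27.) With these numerical data, let $b\ge3$, $m\ge1$,
$h'=k-mh>0$ and $b'=r-mb>\max\{b,(m-1)b\}$. Then
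$\Phi_{h',b'}(u)+\lfloor2h(t-u)/b\rfloor<k+\varepsilon h$ whenever
$0\le u\le b'$ and $0\le t-u\le mb$.
\end{enumerate}

\begin{proposition}\label{prop:bands}
Every type with $\mu<4/3$ and $c\le2g-2$ is semistable. It is stable if
$c=0$ or $k\nmid cr$.
\end{proposition}
\begin{proof}
For $c=0$ use Proposition~\ref{prop:gap}. Let $c>0$. If $cr/k=2c/\mu$ is an
integer, the model $(c,cr/k)$ is an extension of semistable bundles of
equal slope. Otherwise put $b=\lfloor2c/\mu\rfloor\ge1$ and
$R=r-b-1=\lfloor4g/\mu\rfloor\ge3g$. Then
\[
 \frac{2c}{b+1}<\mu<\frac{2c}b,\qquad\frac{4g}{R+1}<\mu<\frac{4g}R.
\]
Fix $0<t<r$, and let $S$ be a subsheaf of rank $t$ in a model. Write $u$ for
the rank of $S\cap P$, and $i=t-u$ for the rank of its image in $F'$.

Suppose that $t\le R-2$, or that $t=R-1$ and $R\ge4g$. In the model
$(c,b+1)$, Proposition~\ref{prop:gap}(i) gives
\[
 \deg S\le\frac{2cu}{b+1}+\frac{4gi}{R+1}<\mu t.
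\]

For the other values of $t$ use the model $(c,b)$, whose quotient has rank
$R+1$. We have $R-b>(4g-2c)/\mu-1\ge4/\mu-1$. Thus $R-b\ge3$, and
$R-b\ge4$ if $R\ge4g$. Since $i\ge t-b$, it follows that $i\ge2$, and that
$i\ge4$ if $R\ge4g$. Proposition~\ref{prop:gap}(ii), or the trivial bound
when $i=R+1$, gives
\[
 2k-\deg S\ge\frac{2c}b(b-u)+\frac{4g}R(R+1-i)>\mu(r-t).
\]
In each rank, then, one specialization of $F$ has only subsheaves of slope
less than $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We induct on $k$, for all $r$ at once. By Lemma~\ref{lem:known} and
Propositions~\ref{prop:large} and~\ref{prop:bands}, we may assume that
$\mu<4/3$ and $k\ge4g-1$. The remaining argument is that of
\cite[Theorem 9.3]{Liu}.

If $z=\gcd(k,r)>1$, then $k-k/z\ge2g$. The model $(k/z,r/z)$ is then an
extension of semistable bundles of equal slope.

Let $\gcd(k,r)=1$, and suppose that the general $F$ is unstable. There are
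two pairs $(h,b)$ with $hr-kb=\pm1$, $0<h<k$ and $0<b<r$, and their sum is
$(k,r)$. Both fractions $h/b$ are Farey neighbors of $k/r<2/3$, so both are
at most $2/3$. In particular $2\le b\le r-2$. At least one pair has
$h\le\lfloor k/2\rfloor\le c$; fix such a pair. By induction and (L2), $r$
and $b$ are odd. The other pair has even rank $r-b$, so by (L2) it cannot
define a model. This means that $h<2g$.

Suppose $k-h\le4g-2$. The type $(r-b,k-h)$ has coprime entries and
$k-h\ge2g$, so its slope is less than $4/3$. It is stable by
Proposition~\ref{prop:bands}, which contradicts the last assertion of (L2).

Suppose $k-h>4g-2$, and put $m=\lceil2g/h\rceil\ge2$. Then
$2(m-1)h\le4g-2$, so $k>(2m-1)h$. Put $h'=k-mh$ and $b'=r-mb$. We have
$0<h'\le c$ and
\[
 h\bigl(b'-(m-1)b\bigr)=\bigl(k-(2m-1)h\bigr)b+\varepsilon>0.
\]
The quotient of the model $(h',b')$ has type $(mb,mh)$, and is semistable
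by induction. By (L3), this model has no subsheaf of rank
$(r+\varepsilon b)/2$ and degree $k+\varepsilon h$. This again contradicts
(L2), and the proof is complete.
\end{proof}

\end{document}
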